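\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithmic}
\usepackage{algorithm}

\newcommand{\E}{\mathrm{E}}
\newcommand{\Lap}{\mathrm{Lap}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cR}{\mathcal{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}{Fact}

\title{The Minimax Regret of Private Prediction from Experts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to universal constants, the minimax regret of differentially private prediction from $d$ experts over $T$ rounds against an oblivious adversary. For $\epsilon$-differential privacy with $\epsilon\le1$ it is
\[
\Theta\Big(\min\Big\{T,\ \sqrt{T\ln d}+\frac{\ln d\cdot\ln(d+\epsilon T)}{\epsilon}\Big\}\Big).
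\]
We also find the rate for $(\epsilon,\delta)$-privacy whenever $\delta\le1/T^2$. In earlier upper bounds, the cost of privacy was polynomial in $T$ or in $d$. Our learner has two new components:
\begin{enumerate}
\item A private two-state Markov chain whose mean is proportional to a bounded running sum. It avoids the $\ln^{3/2}T$ error of general private counters.
\item A way to choose a constant number of experts at a time, so that each return to the old data is paid for by a gain over the exponential weights benchmark.
\end{enumerate}
The matching lower bounds rest on group privacy.
\end{abstract}

\section{Introduction}
A service that learns from its users must keep acting on what it has learned. Each day it chooses a recommendation, a price or a treatment, and every such choice may disclose something about every earlier user. The basic model of this situation is prediction from expert advice. In each of $T$ rounds a learner picks one of $d$ experts, and then sees the gain of every expert on that round's user. Its \emph{regret} is its shortfall against the best fixed expert. Without privacy, the optimal regret is of order $\sqrt{T\ln d}$ \cite{CL06}.

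The private version has been studied since the work of Dwork, Naor, Pitassi and Rothblum \cite{DNPR10}, but its optimal regret has remained open, even when the gains are fixed in advance. Asi, Feldman, Koren and Talwar \cite{AFKT23b} point out that the upper and lower bounds are polynomially far apart. In this paper we close the gap up to constant factors. There are three difficulties.
\begin{enumerate}
\item The leading expert may change many times. Finding each new leader uses the data of all past individuals again.
\item Even with two experts, a good learner must react to small changes in their running difference. The usual tool is a private counter, but under pure privacy general counters have root mean squared error of order $\ln^{3/2}T/\epsilon$ \cite{HL26}. This turns out to exceed the true cost of privacy.
\item A lower bound must force the learner to reveal many different good experts, although the adversary does not see which ones it plays.
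\end{enumerate}

\subsection{Privacy as a Recurring Expense}
A useful comparison is the analysis of a single statistic by Ghosh and Roth \cite{GR11}. They show that an estimate with error $O(A)$ must use about $1/A$ units of privacy from nearly every individual. Otherwise one could change the data of a group, move the true answer, and leave the output distribution almost intact. They also show that this amount suffices. Designing a mechanism then becomes a matter of buying a known quantity of privacy within a budget.

Both halves of this idea have analogues for a learner who must buy repeatedly. For the lower bounds, we change groups of rounds and show that a learner with low regret would have to react more than privacy allows. For the upper bound, we regard a sample from the exponential weights distribution with rate $\eta$ as a purchase. It takes $O(\eta)$ units of privacy from every past individual, and it resolves cumulative gains at scale $1/\eta$. We arrange that between purchases the learner earns an expected surplus of $1/\eta$ over its benchmark. It spends the surplus on tolerating a coarser scale, which makes the next purchase smaller. The purchases form a geometric series with sum $O(\eta\ln d)$, however long the game lasts.

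\subsection{Results}
Let $\cR^*$ be the least worst-case expected regret of an $(\epsilon,\delta)$-differentially private learner. With the convention $\ln(1/0)=\infty$, define
\[
Q=\min\Big\{\ln d,\ \sqrt{\ln d\,\ln(1/\delta)}\Big\},\qquad
\cR=\sqrt{T\ln d}+\frac{\ln d}{\epsilon}\Big(Q+\ln(2+\epsilon T)\Big).
\]

\begin{theorem}\label{thm:main}
For all $d,T\ge2$, $0<\epsilon\le1$ and $0\le\delta\le1/T^2$,
\[
\cR^*=\Theta(\min\{T,\cR\}),
\]
with universal constants. The upper bound holds for all $\delta\le1/4$, and is attained with $O(d)$ operations on real numbers per round.
\end{theorem}

For example, take $d=T$. Pure privacy then costs only a constant factor in regret exactly when $\epsilon=\Omega(\ln^{3/2}T/\sqrt T)$. The best earlier guarantee of this kind needed approximate privacy and, up to logarithms, $\epsilon\ge T^{-1/4}$ \cite{AKLT24}. Our constants are very large, and we have not tried to optimize them.

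Section~\ref{sec:lower} proves the lower bound. Section~\ref{sec:few} gives a learner for a constant number of experts, and Section~\ref{sec:many} reduces the general problem to that case.

\subsection{Related Work}
\subsubsection{Private Prediction from Experts}
Agarwal and Singh \cite{AS17} use the tree counter of \cite{DNPR10,CSS11} to obtain regret $O(\sqrt{T\ln d}+d\ln d\ln^2T/\epsilon)$ under pure privacy. For large $d$, Asi et al.\ \cite{AFKT23a} obtain $O(\sqrt T\ln d/\epsilon)$. Under approximate privacy, Asi, Koren, Liu and Talwar \cite{AKLT24} obtain $\sqrt{T\ln d}+T^{1/3}\ln d/\epsilon^{2/3}$, up to logarithms in $T$ and $1/\delta$. They show that this is nearly optimal for a family of low-switching algorithms. Li and Ye \cite{LY26} give bounds that scale with the square root of the loss of the best expert.

When some expert has no loss at all, regret $O((\ln^2d+\ln d\ln T)/\epsilon)$ is achievable with constant probability \cite{AFKT23b}. Our result shows that this cost of privacy needs no such assumption. We take from \cite{AFKT23b} the plan of sampling from old data at the start of a phase and monitoring new data during it. We take from \cite{AKLT24} the device of measuring gains against a second sampled expert, which removes a dependence on the history.

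\subsubsection{Lower Bounds}
A lower bound of $\Omega(\ln d/\epsilon)$ appears in \cite{AFKT23b}. Theorem~\ref{thm:dimension} improves it by the factor $Q$. The proof uses the Beta prior fingerprinting argument of Steinke and Ullman \cite{SU17}, and their use of groups to obtain a dependence on $\delta$ \cite{SU16}. Adaptive adversaries can force far larger regret by spoiling each expert that the learner plays \cite{AFKT23a}. We imitate this with random lifetimes.

Lower bounds that grow with $\ln T$ are known for private online classification \cite{CLNSS24,DSS24,LWY24,San26}, including bounds that scale with the Littlestone dimension. Theorem~\ref{thm:horizon} is a version of this known phenomenon, closest to the result of Li, Wang and Ye \cite{LWY24}. We include a short proof with the parameters that we need.

\subsubsection{Relationship to the Online Learning Literature}
The deterministic recursion inside our Markov chain is the Fixed Share update of Herbster and Warmuth \cite{HW98}. What we add is that its derivative in the logarithm of the share rate can be sampled with pure privacy. Small pools of experts were used to save memory by Peng and Zhang \cite{PZ23} and Peng and Rubinstein \cite{PR23}. Our accounting for a decreasing learning rate is standard; see for example \cite{REGK14}.

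\section{Preliminaries}
\subsection{Prediction from Experts}
A sequence $g=(g_1,\dots,g_T)$ of gain vectors $g_t\in[0,1]^d$ is fixed in advance. In round $t$ the learner, who knows $T$ and has seen $g_1,\dots,g_{t-1}$, plays a random expert $X_t\in[d]$. Write $G_t=g_1+\dots+g_t$. The regret is
\[
\max_xG_T(x)-\E\sum_{t=1}^Tg_t(X_t).
\]

\subsection{Differential Privacy}
\begin{definition}[\cite{DMNS06,DR14}]
A learner $A$ is $(\epsilon,\delta)$-differentially private if, for all $g,g'$ that differ in one round and all sets $S$ of play sequences,
$\Pr[A(g)\in S]\le e^\epsilon\Pr[A(g')\in S]+\delta$.
\end{definition}

Iterating the definition and summing a geometric series gives group privacy.
\begin{fact}\label{fact:group}
If $g,g'$ differ in at most $n$ rounds, then $\Pr[A(g)\in S]\le e^{\epsilon n}(\Pr[A(g')\in S]+\delta/\epsilon)$.
\end{fact}

Two sequences are \emph{$\kappa$-close} if they differ in only one round, and there by at most $\kappa$ in each coordinate. A procedure has \emph{privacy loss} $c$ on a pair of inputs if the likelihood ratio of its two output distributions lies in $[e^{-c},e^c]$.

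\begin{fact}[Composition \cite{DR14,BS16}]\label{fact:compose}
Suppose that, given the earlier outputs, the $j$th of a sequence of procedures has privacy loss $\epsilon_j$. Then the sequence has privacy loss $\sum_j\epsilon_j$. For every $\delta>0$ it also satisfies the $(\epsilon',\delta)$ inequality with $\epsilon'=\frac12\sum_j\epsilon_j^2+(2\ln(1/\delta)\sum_j\epsilon_j^2)^{1/2}$.
\end{fact}

Let $\Lap(b)$ have density $e^{-|x|/b}/(2b)$, and put
\[
\Lambda=2\ln(T+1)\ge2.
\]
A \emph{threshold test} adds $\Lap(1/(8\Lambda))$ to a threshold $v$, and independent $\Lap(1/(4\Lambda))$ noise to each of at most $T$ queries. It halts at the first noisy query that reaches the noisy threshold.

\begin{fact}[{\cite[Theorem 3.23]{DR14}}]\label{fact:test}
If each query changes by at most $\Delta$, the halting time of a threshold test has privacy loss $16\Lambda\Delta$.
\end{fact}

Call the test \emph{accurate} if all $T+1$ noise variables have magnitude below $1/2$. This has probability at least $1-(T+1)^{-3}$. An accurate test never halts on a query below $v-1$, and never continues past a query that is at least $v+1$.

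\begin{remark}\label{rem:stages}
Our learners run in stages of random length. The record of a stage includes its end time, and depends only on earlier records and on gains up to that time. The likelihood ratio of a list of records is the product of the conditional ratios, and stages that end before the changed round contribute the factor $1$. To bound the factor of any other stage, we may let its components run until round $T$, since its record is a function of that longer run.
\end{remark}

\section{The Regret That Privacy Forces}\label{sec:lower}
In this section the learner is $(\epsilon,\delta)$-private, with $\epsilon\le1$ and $\delta\le1/T^2$. We use the classical lower bound $\Omega(\min\{T,\sqrt{T\ln d}\})$, which needs no privacy \cite{CL06}, and prove one theorem for each remaining term of $\cR$.

\subsection{The Cost of Many Experts}
We let experts expire at random, so that the learner must find a new good expert about $\ln d$ times.

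\begin{theorem}\label{thm:dimension}
$\cR^*=\Omega(\min\{T,\ Q\ln d/\epsilon\})$.
\end{theorem}
\begin{proof}
Let $K=\max\{1,\lfloor\log_{16}d\rfloor\}$. If $T<10K$, the classical bound is $\Omega(T)$, so assume $T\ge10K$. We may also assume $\epsilon\ge K/T$: at that value the claimed bound is already $\Omega(T)$, and decreasing $\epsilon$ cannot decrease $\cR^*$. Hence
\begin{equation}\label{eq:delta}
K\delta/\epsilon\le T\delta\le\sqrt\delta\le1/10.
\end{equation}

Suppose first that $K<10^4$, and let $n=\lfloor1/\epsilon\rfloor\le T$. For $i=1,2$, consider the sequence in which expert $i$ gains $1$ in each of the first $n$ rounds and all other gains are $0$. Fix $t\le n$, and let $\pi_i$ be the probability that $X_t\ne i$ on sequence $i$. Fact~\ref{fact:group} gives $1-\pi_1\le e(\pi_2+1/10)$, so $\pi_1+\pi_2\ge1/4$. One of the two sequences therefore has regret at least $n/8$, which suffices.

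Now let $K\ge10^4$, and put
\[
\ell=\min\{10^{-4}K,\ \tfrac14\ln(1/\delta)\},\qquad
m=\Big\lfloor\frac K{50}\sqrt{K/\ell}\Big\rfloor,\qquad
n=\Big\lfloor\frac{\min\{T,\ell m/\epsilon\}}K\Big\rfloor.
\]
Then $\ell\ge1$, $m\ge2K$ and $n\ge1$. Independently for each expert $x$, draw:
\begin{itemize}
\item an integer lifetime $J_x\ge0$ with $\Pr[J_x\ge j]=4^{-j}$;
\item a bias $\mu_x\in[-1,1]$ with density proportional to $(1-\mu^2)^K$;
\item independent signs $\xi_1(x),\dots,\xi_m(x)$ with mean $\mu_x$, whose average we call $\bar\xi(x)$.
\end{itemize}
Split the first $nK$ rounds into $K$ blocks of length $n$. For round $t$ in block $j$, draw an independent uniform $r_t\in[m]$ and set
\[
g_t(x)=\tfrac12+\tfrac12\xi_{r_t}(x)\one[J_x\ge j].
\]
All later gains equal $1/2$. By \emph{excess} we mean total gain minus $T/2$.

\emph{The best expert.} Integrating over $[0.5,0.7]$ shows that $\Pr[\mu_x\ge1/2]\ge2^{-K}/10$. Since $d\ge16^K$, with probability at least $0.9$ some expert has $\mu_x\ge1/2$ and $J_x\ge K$. So the best expert has expected excess at least $\frac12(0.45-0.1)nK=0.175\,nK$.

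\emph{The learner.} Choose a uniform position in $[n]$, and let $Y_j$ be the play at that position of block $j$. Let $F_x$ count the $j$ with $Y_j=x$ and $J_x\ge j$. Since $r_t$ is independent of $(X_t,\xi,J)$, the learner's expected excess is $\frac n2\E\langle F,\bar\xi\rangle$. The play $Y_j$ depends on the lifetimes only through the values $\min\{J_x,j\}$. Thus $\Pr[J_{Y_j}\ge j']\le4^{j-j'}$ for $j'>j$, and
\begin{equation}\label{eq:F}
\E\|F\|_2^2\le K+2\sum_{j<j'}4^{j-j'}\le2K.
\end{equation}

The count $F_x$ depends on $\mu_x$ only through the signs. Differentiating their likelihood, and then integrating by parts against the density of $\mu_x$, gives
\[
m\,\E[F_x(\bar\xi(x)-\mu_x)]
=\E\Big[(1-\mu_x^2)\frac{d}{d\mu_x}\E[F_x\mid\mu_x]\Big]
=(2K+2)\,\E[F_x\mu_x].
\]
Consequently
\begin{equation}\label{eq:finger}
\E\langle F,\bar\xi\rangle=\Big(1+\frac m{2K+2}\Big)\frac1m\sum_{r=1}^m\E\langle F,\xi_r-\mu\rangle.
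\end{equation}

Fix $r$, and let $U=\langle F,\xi_r-\mu\rangle/\|F\|_2$, with $U=0$ if $F=0$. As $F$ has at most $K$ nonzero entries, $U\le2\sqrt K$. Suppose that in the learner's input we replaced $\xi_r$ by a fresh copy with the same biases. Hoeffding's inequality would then give $\Pr[U>u]\le e^{-u^2/2}$ for $u\ge0$, whatever the indices $r_t$. The replacement changes at most $n_r=|\{t:r_t=r\}|$ rounds, and $\E e^{\epsilon n_r}\le\exp(2\epsilon nK/m)\le e^{2\ell}$. By Fact~\ref{fact:group}, on the actual input,
\[
\Pr[U>u]\le e^{2\ell}(e^{-u^2/2}+\delta/\epsilon).
\]
Using \eqref{eq:delta} and $e^{2\ell}\sqrt\delta\le1$, we get
\[
\E[\max\{U,0\}^2]\le\int_0^\infty\min\{1,e^{2\ell-z/2}\}\,dz+4Ke^{2\ell}\delta/\epsilon\le4\ell+6\le10\ell.
\]
By \eqref{eq:F} and Cauchy--Schwarz, $\E\langle F,\xi_r-\mu\rangle\le\sqrt{20K\ell}$. By \eqref{eq:finger}, the learner's expected excess is at most
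\[
\frac{nK}2\sqrt{20}\Big(\sqrt{\ell/K}+\frac m{2K}\sqrt{\ell/K}\Big)\le\frac{nK}2\sqrt{20}\,(0.01+0.01)<0.05\,nK.
\]
Some sequence therefore has regret at least $nK/8=\Omega(\min\{T,K\sqrt{K\ell}/\epsilon\})$, and $\sqrt{K\ell}=\Theta(Q)$.
\end{proof}

\subsection{The Cost of a Long Horizon}
Here one expert starts to fail at a random moment, and its failures are spread evenly over all time scales. A learner that avoids them reveals that moment.

\begin{theorem}\label{thm:horizon}
There is a constant $C_0$ such that $\cR^*=\Omega(\ln d\,\ln(\epsilon T)/\epsilon)$ whenever $\epsilon T\ge d^{C_0}$.
\end{theorem}
\begin{proof}
Let $K=\lfloor\log_2d\rfloor$. Label the experts by vectors in $\{\pm1\}^K$, using every label. Form $K$ blocks, each made of $2^L$ cells of $\lceil1/\epsilon\rceil$ rounds, with $L$ as large as possible. Leftover rounds have zero gains. For large $C_0$, $L$ exceeds any prescribed constant and $L=\Omega(\ln(\epsilon T))$. Also $\delta/\epsilon\le1/(\epsilon T)\le2^{-L}$.

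In block $i$, an expert's gain will depend only on its $i$th sign. Once the earlier blocks are fixed, the $i$th sign $\sigma_t$ of the play is a private learner for two experts $\pm1$. The regrets of the blocks add. So it suffices to force regret $\Omega(L/\epsilon)$ in one block.

Place a complete binary tree over the cells, and take a uniform path down from the root. Let $e_j=1$ if step $j$ goes left, and $e_j=-1$ otherwise. Let $I_j$ be the set of rounds under the child not taken at step $j$. Write $\bar\sigma(I)$ for the average of $\sigma$ on $I$, and define
\[
H(\sigma)=\sum_{j=1}^Le_j\bar\sigma(I_j).
\]

Fix any sign sequence $\sigma$. Let $M_j$ be its average under the node at depth $j$ on the path. Let $M_{j-1}-D_j$ and $M_{j-1}+D_j$ be the averages under the left and right children available at step $j$. Then $M_j=M_{j-1}-e_jD_j$ and $e_j\bar\sigma(I_j)=e_jM_{j-1}+D_j$. Moreover
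\[
D_j\le\tfrac14+D_j^2=\tfrac14+M_j^2-M_{j-1}^2+2e_jD_jM_{j-1}.
\]
Hence $H(\sigma)\le L/4+1+\sum_je_jM_{j-1}(1+2D_j)$. The last sum is a martingale with increments bounded by $3$. For $L\ge100$, Azuma's inequality gives
\begin{equation}\label{eq:azuma}
\Pr[H(\sigma)\ge0.3L]\le e^{-L/11250}.
\end{equation}

Now draw a uniform sign $s$, and put $\nu=10^{-5}/\epsilon$. For each $j$ with $e_j=1$, mark each round of $I_j$ independently with probability $\nu/|I_j|$. Expert $-s$ gains $0$ in marked rounds, and all other gains are $1$. The sets $I_j$ with $e_j=-1$ precede all marks, so the plays there are independent of $s$. Given the path and $s$, the mark of a round is independent of the play in that round. The expected regret is therefore
\[
\frac\nu2\,\E\sum_{j:e_j=1}\big(1-s\bar\sigma(I_j)\big)=\frac\nu2\Big(\frac L2-\E H(s\sigma)\Big).
\]
On the input with no marks, $s\sigma$ is independent of the path, and \eqref{eq:azuma} applies to it. Given the path and $s$, the number $n$ of marks satisfies $\E e^{\epsilon n}\le e^{2\epsilon\nu L}$. By Fact~\ref{fact:group}, on the marked input,
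\[
\Pr[H(s\sigma)\ge0.3L]\le e^{2\cdot10^{-5}L}\big(e^{-L/11250}+2^{-L}\big)\le0.1
\]
for large $L$. Since $H\le L$, we get $\E H(s\sigma)\le0.4L$. The expected regret is at least $\nu L/20$.
\end{proof}

\begin{corollary}\label{cor:lower}
$\cR^*=\Omega(\min\{T,\cR\})$.
\end{corollary}
\begin{proof}
If $\epsilon T\ge d^{C_0}$, combine the two theorems with the classical bound. Otherwise $\ln(2+\epsilon T)=O(\ln d)$. Since also $\ln(2+\epsilon T)\le\ln(1/\delta)$, we have $\ln(2+\epsilon T)=O(Q)$, and Theorem~\ref{thm:horizon} is not needed.
\end{proof}

\section{Deriving a Learner for Few Experts}\label{sec:few}
\subsection{Tracking a Sum with One Bit}
A learner for two experts does not need an accurate estimate of their running difference. It needs only a random sign with the right mean. The following procedure supplies one. It takes real inputs $z_1,z_2,\dots$ and a parameter $W>0$.

\begin{algorithm}[H]
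\textbf{OneBit}$(W)$:
\begin{algorithmic}
\STATE \textbf{Draw} $\theta$ uniformly from $[0,W]$ and $\sigma_1$ uniformly from $\{\pm1\}$. \textbf{Let} $\lambda=e^{-\theta}$ and $y_1=0$.
\FOR{$t=1,2,\dots$}
\STATE \textbf{Output} $\sigma_t$, read $z_t$, and let $u_t=y_t+z_t$.
\STATE \textbf{Let} $\sigma_{t+1}=-\sigma_t$ with probability $\lambda e^{-\sigma_tu_t}/(1+\lambda e^{-\sigma_tu_t})$, and $\sigma_{t+1}=\sigma_t$ otherwise.
\STATE \textbf{Let} $y_{t+1}=u_t+\ln(1+\lambda e^{-u_t})-\ln(1+\lambda e^{u_t})$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:onebit}
Let $S_t=z_1+\dots+z_t$.
\begin{enumerate}
\item If one input changes by at most $\Delta$, the output sequence of OneBit has privacy loss $2\Delta$.
\item If $|S_r|\le m$ for all $r<t$, and $te^{m+1-W}\le1$, then $|W\,\E\sigma_t-S_{t-1}|\le te^{m+1-W}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Given $\theta$, the numbers $y_t$ and $u_t$ are deterministic. The probabilities of flipping up and down are
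\[
a_t=\frac{\lambda e^{u_t}}{1+\lambda e^{u_t}},\qquad b_t=\frac{\lambda e^{-u_t}}{1+\lambda e^{-u_t}}.
\]
As a function of $(u_t,\theta)$, the value $y_{t+1}$ has partial derivatives
\begin{equation}\label{eq:partials}
1-a_t-b_t=\frac{1-\lambda^2}{(1+\lambda e^{u_t})(1+\lambda e^{-u_t})}\in[0,1]
\qquad\text{and}\qquad a_t-b_t.
\end{equation}

For the first claim, fix $\theta$ and a finite output sequence. Up to a term that does not depend on the inputs, its log-probability is
\[
-\sum_{t:\,\sigma_{t+1}\ne\sigma_t}\sigma_tu_t\ -\ \sum_t\ln(1+\lambda e^{-\sigma_tu_t}).
\]
Differentiate in $z_{t_0}$, and let $D_t=\partial u_t/\partial z_{t_0}$. Then $D_t=0$ for $t<t_0$, $D_{t_0}=1$, and $D_{t+1}=(1-a_t-b_t)D_t$ for $t\ge t_0$. So from $t_0$ on, $D_t$ is nonnegative and nonincreasing. Successive flips have opposite directions. The derivative of the first sum is therefore an alternating sum of nonincreasing terms, and has magnitude at most $1$. The derivative of the second has magnitude at most
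\[
\sum_{t\ge t_0}(a_t+b_t)D_t=\sum_{t\ge t_0}(D_t-D_{t+1})\le1.
\]
Thus the log-probability is $2$-Lipschitz in $z_{t_0}$. Averaging the probabilities over $\theta$ proves the claim.

For the second claim, let $q_t=\E[\sigma_t\mid\theta]$. Then $q_1=0$ and $q_{t+1}=(1-a_t-b_t)q_t+a_t-b_t$. By \eqref{eq:partials}, $dy_t/d\theta$ obeys the same recursion with the same initial value. So $q_t=dy_t/d\theta$. At $\theta=0$ we have $\lambda=1$ and every $y_t$ vanishes. Hence
\[
W\,\E\sigma_t=\int_0^Wq_t\,d\theta=y_t\big|_{\theta=W}.
\]
At $\theta=W$ we have $|y_{r+1}-u_r|\le e^{|u_r|-W}$. Induction on $r<t$ now gives $|u_r|\le m+1$ and $|y_{r+1}-S_r|\le re^{m+1-W}$.
\end{proof}

\subsection{Removing the Bound on the Sum}
We now cut time into episodes within which the running difference is bounded, and update exponential weights only between episodes. Stale and noisy weights lose a little in each episode. OneBit wins this loss back.

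Call the experts $\pm1$. Given $0<\gamma\le1$, put $z_t=\gamma(g_t(+1)-g_t(-1))$. Let $c$ be the supremum of $\E[h^2e^{|h|/2}]$ over $h=\Delta+\Lap(1)$ with $|\Delta|\le4$. This is a finite constant greater than $1$. Put $\beta=1/(10c)$.

\begin{algorithm}[H]
\textbf{TwoExperts}$(\gamma)$: start with $\hat S=0$ and repeat the following episode.
\begin{algorithmic}
\STATE \textbf{Let} $q=\tanh(\beta\hat S)$, and let $\Delta$ denote the running sum of the $z_t$ in this episode.
\STATE \textbf{Play} $\mathrm{sign}(q)$ throughout, with probability $|q|$. Otherwise play the outputs of a fresh OneBit$(5\Lambda)$ on the inputs $\Lambda z_t$.
\STATE \textbf{Stop} when a threshold test with threshold $2$, given $|\Delta|$ after each round, halts.
\STATE \textbf{Add} $\Delta+\Lap(1)$ to $\hat S$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:two}
There is a constant $C_1\ge1$ such that, for every $n\le T$, TwoExperts has regret at most $C_1(1/\gamma+\gamma n)$ on the first $n$ rounds. On $\kappa$-close inputs it has privacy loss $O(\Lambda\gamma\kappa)$.
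\end{theorem}
\begin{proof}
Let the record of an episode consist of its plays, its end time and the new $\hat S$. On $\kappa$-close inputs one $z_t$ changes by at most $2\gamma\kappa$. Given the earlier records, only the episode containing that round is affected. Its privacy loss is at most $4\Lambda\gamma\kappa$ for OneBit, $32\Lambda\gamma\kappa$ for the test, and $2\gamma\kappa$ for the update. Remark~\ref{rem:stages} gives the privacy claim.

The regret equals $(|S_n|-\E\sum_{t\le n}X_tz_t)/(2\gamma)$, where $S_n=\sum_{t\le n}z_t$. For the analysis, end the last episode at round $n$ and update $\hat S$ there too. Let $\psi(x)=\beta^{-1}\ln\cosh(\beta x)$. We have $\psi'(\hat S)=q$, $\psi''(\hat S)=\beta(1-q^2)$ and $\psi''(x+h)\le e^{2\beta|h|}\psi''(x)$. By Taylor's theorem,
\begin{equation}\label{eq:taylor}
\psi(\hat S+h)-\psi(\hat S)\le qh+\beta(1-|q|)h^2e^{|h|/2}.
\end{equation}

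Consider an episode, and condition on the past and on the noise of its test. This fixes its length $n'$ and its final sum $\Delta$. Suppose the test is accurate. Then the partial sums before the final round have magnitude at most $3$, and $|\Delta|\le4$. Also $|\Delta|\ge1$ unless the episode is the last. By \eqref{eq:taylor}, the expected increase of $\psi(\hat S)$ is at most
\[
q\Delta+(1-|q|)/10.
\]
Apply Theorem~\ref{thm:onebit} with $m=3\Lambda$ and $W=5\Lambda$. Each output of OneBit has mean within $Te^{1-2\Lambda}\le1/T$ of one fifth of the preceding partial sum. The products of each $z_t$ with its preceding partial sum add up to $(\Delta^2-\sum z_t^2)/2$. So the expectation of $\sum X_tz_t$ over the episode is at least
\[
q\Delta+(1-|q|)\Delta^2/10-\gamma^2n'-n'/T.
\]
The expected increase of $\psi$ exceeds this by at most $\gamma^2n'+n'/T$, plus $1/10$ in the last episode.

If the test is not accurate, the expected difference is at most $2T+1$, because $\psi$ is $1$-Lipschitz. These cases contribute at most $T(2T+1)/(T+1)^3\le1$ in total. Summing over episodes, the final $\hat S$ satisfies
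\[
\E\psi(\hat S)-\E\sum_{t\le n}X_tz_t\le\gamma^2n+3.
\]
Finally $\E\hat S=S_n$ and $\psi(x)\ge|x|-1/\beta$, so $\E\psi(\hat S)\ge|S_n|-1/\beta$.
\end{proof}

\begin{corollary}\label{cor:few}
For each $P$ there are constants $\eta_0\le1$ and $C_2$ with the following property. For $0<\eta\le\eta_0$ there is a learner FewExperts$(\eta)$ for $P$ experts with regret at most $1/\eta+C_2\eta n$ on the first $n$ rounds, for every $n\le T$. On $\kappa$-close inputs it has privacy loss $C_2\Lambda\eta\kappa$.
\end{corollary}
\begin{proof}
Use $P-1$ independent copies of TwoExperts with $\gamma=C_1P\eta$, and let $\eta_0=1/(C_1P)$. Copy $1$ chooses between experts $1$ and $2$. Copy $i>1$ chooses between the play of copy $i-1$ and expert $i+1$. Conditioned on all plays of the earlier copies, copy $i$ faces a fixed sequence, and $\kappa$-close inputs remain $\kappa$-close. So the regret bounds add, and so do the privacy losses.
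\end{proof}

\section{Deriving a Learner for Many Experts}\label{sec:many}
Our benchmark is the exponential weights potential
\[
\Phi_\eta(t)=\frac1\eta\ln\sum_xe^{\eta G_t(x)}\ \ge\ \max_xG_t(x).
\]
The learner works in phases. In each phase it builds a constant number of strategies, the best of which outgains the potential in expectation, and it runs FewExperts on them.

\subsection{Finding an Expert While It Is Rising}
Consider a phase that starts after round $s<T$, with rate $\eta\le1$. Let $p(x)\propto e^{\eta G_s(x)}$ be the distribution of the exponential mechanism \cite{MT07}. Fix an expert $y$, called the \emph{anchor}. For $s\le t\le T$ define
\begin{align*}
a_t(x)&=\eta\sum_{r=s+1}^t\big(g_r(x)-g_r(y)\big),& h_t(x)&=\max_{s\le r\le t}a_r(x),\\
w_t(x)&=\Big(\sum_{r=s}^te^{\Lambda a_r(x)}\Big)^{2/\Lambda},& Z_t&=\sum_xp(x)w_t(x).
\end{align*}
Thus $a_t(x)$ is the lead of $x$ over the anchor, and $w_t(x)$ is a smoothed record of its largest lead. The weights increase in $t$ from $w_s(x)=1$. Since $(T+1)^{2/\Lambda}=e$ and $h_t\le h_{t-1}+1$,
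\begin{equation}\label{eq:w}
e^{2h_t(x)}\le w_t(x)\le e^{2h_t(x)+1},\qquad w_t(x)\le e^3w_{t-1}(x).
\end{equation}

An \emph{alarm} fires at most once. If it has not fired yet, then after round $t>s$ it fires and names $x$ with probability $p(x)(w_t(x)-w_{t-1}(x))/Z_t$. By telescoping,
\begin{equation}\label{eq:alarm}
\Pr[\text{silent through }t]=\frac1{Z_t},\qquad
\Pr[\text{names $x$ at $t$}]=\frac{p(x)(w_t(x)-w_{t-1}(x))}{Z_{t-1}Z_t}.
\end{equation}

\begin{proposition}\label{prop:alarm}
On $\kappa$-close inputs that differ in round $t_0$, an alarm with a given anchor has privacy loss $6\eta\kappa$ if $t_0\le s$, and $8\Lambda\eta\kappa$ if $t_0>s$.
\end{proposition}
\begin{proof}
If $t_0\le s$, the weights are unchanged, while $p(x)$ and each $Z_t$ change by a factor of at most $e^{2\eta\kappa}$. Apply \eqref{eq:alarm}.

If $t_0>s$, then $p$ is unchanged and each $a_r(x)$ moves by at most $2\eta\kappa$. So each $Z_t$ changes by a factor of at most $e^{4\eta\kappa}$. Also
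\[
w_t(x)-w_{t-1}(x)=\frac2\Lambda\int_0^1e^{\Lambda a_t(x)}\Big(\sum_{r=s}^{t-1}e^{\Lambda a_r(x)}+ue^{\Lambda a_t(x)}\Big)^{2/\Lambda-1}du
\]
changes by a factor of at most $e^{4\Lambda\eta\kappa}$. The total is $(4\Lambda+8)\eta\kappa\le8\Lambda\eta\kappa$.
\end{proof}

A \emph{trader with target $v$} is the following strategy. It plays $y$ until its own alarm fires, say at time $r$, naming $x$. It then plays $x$, and after each round $t$ it gives its \emph{profit} $a_t(x)-a_r(x)$ to a threshold test with threshold $v$. When the test halts, the trader \emph{closes} and plays $y$ from then on. A closed trader's gain exceeds that of $y$ by its profit divided by $\eta$.

\begin{proposition}\label{prop:trader}
Fix $t$ with $\zeta=\frac12\ln Z_t\ge5$. With probability at least $\frac12e^{-4\zeta}$, a trader with target $\lfloor\zeta\rfloor-4$ closes by time $t$ with profit at least $\zeta-6$.
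\end{proposition}
\begin{proof}
Let $B=\{x:w_t(x)\ge Z_t/2\}$, so that $\sum_{x\in B}p(x)w_t(x)\ge Z_t/2$. For $x\in B$, let $r(x)$ be the last time $r\ge s$ with $w_r(x)\le4e^3w_t(x)/Z_t$. It exists because $w_s(x)=1$, and $r(x)<t$ because $Z_t>4e^3$. By \eqref{eq:w}, $w_{r(x)}(x)\ge4w_t(x)/Z_t\ge2$. By \eqref{eq:alarm}, the alarm names some $x\in B$ at a time $r\le r(x)$ with probability at least
\[
\frac1{Z_t^2}\sum_{x\in B}p(x)\big(w_{r(x)}(x)-1\big)\ge\frac1{Z_t^2}\sum_{x\in B}p(x)\frac{2w_t(x)}{Z_t}\ge e^{-4\zeta}.
\]
In that event, \eqref{eq:w} gives
\[
h_t(x)-h_r(x)\ge\tfrac12\big(\ln w_t(x)-1-\ln w_r(x)\big)\ge\tfrac12(\ln Z_t-4-\ln4)\ge\zeta-3.
\]
So at some time $t'\in(r,t]$ we have $a_{t'}(x)-a_r(x)\ge\zeta-3$, which exceeds the target by at least $1$. If the test is accurate, it halts by time $t'$ with profit at least $\lfloor\zeta\rfloor-5\ge\zeta-6$. It is accurate with probability at least $1/2$, independently of the alarm.
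\end{proof}

\subsection{Earning a Surplus in Each Phase}
Fix the constants
\[
k=\lceil e^{30}\rceil,\qquad V=61,\qquad M=\lceil2ke^{4V}\rceil,\qquad P=k+kVM,
\]
and take $\eta_0$ and $C_2$ from Corollary~\ref{cor:few} for this $P$. Let $N=\ln d+V+2$.

\begin{algorithm}[H]
\textbf{ManyExperts}$(\eta_1)$: for $j=1,2,\dots$, run the following phase with $\eta=\eta_j=\eta_1(1+1/N)^{1-j}$.
\begin{algorithmic}
\STATE \textbf{Let} $s$ be the number of rounds so far. \textbf{Draw} anchors $y_1,\dots,y_k$ independently from $p$.
\STATE \textbf{Start}, for each anchor, $k$ alarms (its \emph{clock}) and $M$ traders for each target in $[V]$. Given the anchors, all of these are independent.
\STATE \textbf{Play} a fresh FewExperts$(\eta)$, whose $P$ experts are the anchors and the traders.
\STATE \textbf{Stop} when every alarm of every clock has fired, or at round $T$.
\end{algorithmic}
\end{algorithm}

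Let $\tau$ be the last round of a phase, and let $\Gamma^*$ be the largest gain of one of its $P$ strategies in rounds $s+1,\dots,\tau$. The \emph{surplus} of the phase is
\[
S=\eta\big(\Gamma^*-\Phi_\eta(\tau)+\Phi_\eta(s)\big).
\]

\begin{theorem}\label{thm:surplus}
Conditioned on the earlier phases, $\E S\ge2\Pr[\tau<T]-(V+1)\Pr[\tau=T]$.
\end{theorem}
\begin{proof}
Imagine that all alarms and traders run until round $T$. Define
\[
f_t(x)=\eta\big(G_t(x)-G_s(x)-\Phi_\eta(t)+\Phi_\eta(s)\big),\qquad
\rho_t=\tfrac12\ln\E_{x\sim p}e^{2f_t(x)}.
\]
Then $\E_{x\sim p}e^{f_t(x)}=1$, so $\rho_t\ge0$. Write $Z^i_t$ for $Z_t$ with anchor $y_i$. Let $\tau_i$ be the time at which the last alarm of clock $i$ fires, or $T$ if one of them never does. Put $\zeta_i=\frac12\ln Z^i_{\tau_i}$ and $\zeta^*=\max_i\zeta_i$. Choose $i^*$ with $\tau_{i^*}=\tau$.

For anchor $y_i$ we have $a_t(x)=f_t(x)-f_t(y_i)$, so \eqref{eq:w} gives $Z^i_t\ge e^{2\rho_t-2f_t(y_i)}$. In particular,
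\begin{equation}\label{eq:last}
S\ge f_\tau(y_{i^*})\ge\rho_\tau-\zeta_{i^*}\ge-\zeta^*.
\end{equation}
We next exclude four bad events, each of probability at most $1/k$.
\begin{enumerate}
\item \emph{$\zeta^*>V$.} If $\zeta_i>u$, then $Z^i_{\tau_i-1}>e^{2u-3}$ by \eqref{eq:w}. Some alarm of clock $i$ is then silent through the first $t$ with $Z^i_t>e^{2u-3}$. By \eqref{eq:alarm}, $\Pr[\zeta^*>u]\le k^2e^{3-2u}$. Hence $\Pr[\zeta^*>V+u]\le e^{-2u}/k$ for $u\ge0$. This also shows that $\E\max\{\zeta^*-V,0\}\le1/k$.

\item \emph{Some $i$ has $\tau_i<T$ and $\zeta_i<10$.} All alarms of clock $i$ must then fire by the last $t$ with $Z^i_t<e^{20}$. The total probability is at most $k(1-e^{-20})^k\le1/k$.

\item \emph{Some $i$ has $10\le\zeta_i\le V$, but none of its traders closes by $\tau_i$ with profit at least $\zeta_i-6$.} Condition on the anchors and clocks, and apply Proposition~\ref{prop:trader} with $t=\tau_i$. The total probability is at most $k\exp(-Me^{-4V}/2)\le1/k$.

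\item \emph{Some $i$ has $\rho_{\tau_i}<9$, but $f_{\tau_i}(y_l)<-1$ for all $l\ne i$.} For fixed $t$ with $\rho_t<9$, the Paley--Zygmund inequality gives $\Pr_{x\sim p}[e^{f_t(x)}\ge1/2]\ge e^{-18}/4\ge e^{-20}$. The anchors $y_l$ with $l\ne i$ are independent of $\tau_i$. The total probability is at most $k(1-e^{-20})^{k-1}\le1/k$.
\end{enumerate}

Suppose that $\tau<T$ and that no bad event occurs. Every anchor then has $\zeta_i\ge10$ and a closed trader with profit at least $\zeta_i-6$. So
\[
S\ge f_\tau(y_i)+\zeta_i-6\qquad\text{for every }i.
\]
If $\rho_\tau\ge9$, take $i=i^*$ and use \eqref{eq:last} to get $S\ge3$. If $\rho_\tau<9$, some anchor has $f_\tau(y_i)\ge-1$, and again $S\ge3$. Using \eqref{eq:last} in all other cases, we always have
\[
S\ge3\cdot\one[\tau<T]-V\cdot\one[\tau=T]-(V+3)\one[\text{bad}]-\max\{\zeta^*-V,0\}.
\]
The last two terms cost at most $(4V+13)/k\le1$ in expectation.
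\end{proof}

\subsection{Spending the Surplus on Privacy}
\begin{theorem}\label{thm:many}
For $\eta_1\le\eta_0$, ManyExperts has regret at most $N/\eta_1+C_2\eta_1T$. There is a constant $C_3$ such that, for $\epsilon\le1$ and $\delta\le1/4$, it satisfies the $(\epsilon,\delta)$ inequality on $\kappa$-close inputs whenever $C_3\kappa\eta_1(\Lambda+Q)\le\epsilon$.
\end{theorem}
\begin{proof}
The anchors, clocks and traders do not depend on the coins of FewExperts. Conditioning on them fixes the length of a phase and the gains of its $P$ strategies. Let $\Gamma$ be the learner's gain in the phase. Corollary~\ref{cor:few} and Theorem~\ref{thm:surplus} give, conditioned on earlier phases,
\[
\E\big[\Gamma-\Phi_\eta(\tau)+\Phi_\eta(s)+C_2\eta(\tau-s)\big]\ge\frac{\Pr[\tau<T]-(V+2)\Pr[\tau=T]}\eta.
\]
Let the phase boundaries be $0=s_0<s_1<\dots<s_J=T$. Summing over phases, the expected total gain is at least
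\[
\E\Big[\sum_{j\le J}\big(\Phi_{\eta_j}(s_j)-\Phi_{\eta_j}(s_{j-1})\big)+\sum_{j<J}\frac1{\eta_j}-\frac{V+2}{\eta_J}\Big]-C_2\eta_1T.
\]
The derivative of $\Phi_\eta(t)$ in $1/\eta$ is the entropy of a distribution on $[d]$, so it is at most $\ln d$. Also $\Phi_{\eta_1}(0)=(\ln d)/\eta_1$. The first sum is therefore at least $\max_xG_T(x)-(\ln d)/\eta_J$. By the choice of rates, the second sum equals $N/\eta_J-N/\eta_1$. Since $N=\ln d+V+2$, the terms in $1/\eta_J$ cancel. This proves the regret bound.

For privacy, let the inputs differ in round $t_0$. The record of a phase lists its anchors, the firings and closings within it, its plays and its end time. By Remark~\ref{rem:stages}, phases that end before $t_0$ cost nothing. The phase containing $t_0$ has a constant number of components. By Proposition~\ref{prop:alarm}, Fact~\ref{fact:test} and Corollary~\ref{cor:few}, it has privacy loss $O(\Lambda\eta_1\kappa)$. So the records up to and including this phase have privacy loss $\epsilon/2$ if $C_3$ is large.

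Condition on those records. A later phase $j$ uses $g_{t_0}$ only through $p$, which enters only the anchors and alarms. It has privacy loss $O(\eta_j\kappa)$ by Proposition~\ref{prop:alarm}. Now
\[
\sum_j\eta_j\le(N+1)\eta_1,\qquad\sum_j\eta_j^2\le(N+1)\eta_1^2,\qquad N=O(\ln d).
\]
Use the first bound of Fact~\ref{fact:compose} if $Q=\ln d$, and the second otherwise. For large $C_3$, the later phases together satisfy the $(\epsilon/2,\delta)$ inequality. Composing the two parts finishes the proof.
\end{proof}

It remains to choose $\eta_1$ and to replace $\ln T$ by $\ln(2+\epsilon T)$. Batching does both.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is Corollary~\ref{cor:lower}. For the upper bound, let $C=\max\{3,4C_3\}$. If $C\cR\ge T/2$, play a fixed expert. Otherwise put
\[
b=\Big\lceil\frac{C^2\cR^2}{T\ln d}\Big\rceil\le\frac{2C^2\cR^2}{T\ln d}\le\frac T{2\ln d},\qquad T'=\lceil T/b\rceil.
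\]
Then $T'\ge\max\{2,\ln d\}$. Since $\cR\ge\ln2\cdot\ln d/\epsilon$, we also have
\[
T'\le\frac{2T}b\le\frac{2T^2\ln d}{C^2\cR^2}\le(\epsilon T)^2.
\]
Group the rounds into $T'$ batches of length $b$, padding the last with zero gains. Run ManyExperts with horizon $T'$ and $\eta_1=\eta_0\sqrt{(\ln d)/T'}$ on the batch averages, and hold each play for its whole batch. By Theorem~\ref{thm:many}, the regret is
\[
b\cdot O(\sqrt{T'\ln d})=O(\sqrt{bT\ln d})=O(\cR).
\]
Sequences that differ in one round give $\kappa$-close batch averages with $\kappa=1/b$. For horizon $T'$ we have $\Lambda\le4\ln(2+\epsilon T)$, and
\[
\kappa\eta_1\le\sqrt{\frac{\ln d}{bT}}\le\frac{\ln d}{C\cR}\le\frac\epsilon{C(Q+\ln(2+\epsilon T))}.
\]
So the privacy condition of Theorem~\ref{thm:many} holds. In each round the learner updates a constant number of arrays of length $d$, which gives the running time.
\end{proof}

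\section{Conclusion and Future Directions}
We have determined the minimax regret of private prediction from experts against an oblivious adversary, for $\epsilon\le1$ and $\delta\le1/T^2$. Privacy adds two costs, and the learner pays each about $\ln d$ times. One is $Q/\epsilon$, for finding a new good expert. The other is $\ln(2+\epsilon T)/\epsilon$, for hiding when a change was needed. Several questions remain.
\begin{enumerate}
\item What is the rate for much larger $\delta$? At $\delta\approx1/\ln T$, the dependence on $T$ is open even for realizable classification \cite{San26}.
\item OneBit is simple, but the constants in Section~\ref{sec:many} make ManyExperts impractical. Is there a direct analogue of OneBit with $d$ states?
\item Our guarantee is in expectation, and a single draw of $\theta$ governs a whole episode. What is the optimal regret with high probability?
\item Which other private online algorithms use a counter only through the mean of their actions, and could use OneBit in its place?
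\end{enumerate}

\end{document}
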